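\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\ep}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\starsum}{\sideset{}{^*}\sum}
\newcommand{\twosum}[2]{\sum_{\substack{#1\\#2}}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Moments of Dirichlet $L$-Functions up to the Sixth,\\
for Moduli in a Short Interval}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The moments
\[M_k(q):=\twosum{\chi\bmod q}{\chi\not=\chi_0}|L(\tfrac12,\chi)|^{2k}\]
are expected to be $O_k(\phi(q)(\log q)^{k^2})$ for every real $k\ge0$.
Heath-Brown \cite{HB} proved this when $1/k$ is an integer, and for
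$0<k<2$ under the Generalized Riemann Hypothesis. Under the same
hypothesis Harper's method \cite{Har} covers all $k$. Unconditionally,
when $q$ is prime, Gao and Zhao \cite{GZ} have the upper bound for
$k\le2$, and Gao \cite{Gao} has the matching lower bound for all $k$.
For $k>2$ the unconditional upper bounds for a single modulus lose a
power of $q$; see Miao and Zhang \cite{MZ} for recent progress.

More can be said if one averages over all $q\le Q$. Huxley \cite{Hux}
used the large sieve to obtain sharp bounds for $k=3$ and $4$. Conrey,
Iwaniec and Soundararajan \cite{CIS} went on to study
\[\cM(q):=\sideset{}{^\flat}\sum_{\chi\bmod q}\int_{-\infty}^{\infty}
|\Gamma(\tfrac14+\tfrac{it}2)L(\tfrac12+it,\chi)|^6dt,\]
in which $\chi$ runs over the $\phi^\flat(q)$ even primitive characters,
and $q>1$. The conjectures of \cite{CFKRS} predict that $\cM(q)$ is
asymptotic to
\[\cM_0(q):=42a_3\,\phi^\flat(q)\frac{(\log q)^9}{9!}
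\prod_{p\mid q}\frac{(1-1/p)^5}{1+4/p+1/p^2}
\int_{-\infty}^{\infty}|\Gamma(\tfrac14+\tfrac{it}2)|^6dt,\]
where $a_3=\prod_p(1-1/p)^4(1+4/p+1/p^2)$, and it is shown in \cite{CIS}
that
\begin{equation}\label{CIS}
\sum_{1<q\le Q}\cM(q)\sim\sum_{1<q\le Q}\cM_0(q).
\end{equation}
Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR} have since removed
the integration over $t$. Both papers have error terms which save a small
power of $Q$.

The question considered here is how few moduli are needed in order to
pass beyond the fourth moment. We shall see that a little more than
$\sqrt Q$ consecutive moduli are enough. The following results are
unconditional. In each of them $\ep>0$ is fixed and
\[Q^{1/2+\ep}\le\Delta\le Q.\]
\begin{theorem}\label{T1}
For all real $k\in[0,3]$ we have
\[\sum_{Q<q\le Q+\Delta}M_k(q)\ll_\ep\Delta Q(\log Q)^{k^2}.\]
\end{theorem}
\begin{theorem}\label{T2}
For all real $k\in[0,3]$ the sum over prime moduli satisfies
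\[\sum_{Q<p\le Q+\Delta}M_k(p)\ll_\ep\Delta Q(\log Q)^{k^2-1}.\]
\end{theorem}
\begin{theorem}\label{T3}
As $Q\to\infty$ we have, uniformly in $\Delta$,
\[\sum_{Q<q\le Q+\Delta}\cM(q)\sim\sum_{Q<q\le Q+\Delta}\cM_0(q).\]
\end{theorem}
By Gao's lower bound and the theorem of Baker, Harman and Pintz
\cite{BHP} on primes in short intervals, Theorem \ref{T2} gives the exact
order of magnitude once $\Delta\ge Q^{0.53}$. For example, for large $Q$,
\[\sum_{Q<p\le Q+Q^{0.53}}\ \twosum{\chi\bmod p}{\chi\not=\chi_0}
|L(\tfrac12,\chi)|^5\asymp Q^{1.53}(\log Q)^{21/4}.\]

These results stop short of a single modulus, and we have not removed the
integration over $t$ from Theorem \ref{T3}. The exponent $1/2$ is a
natural limit for the method, since at that point the number of
characters falls to $Q^{3/2}$, which is the length of the approximate
functional equation for $L(s,\chi)^3$. Theorems \ref{T1} and \ref{T2}
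would follow from the Generalized Riemann Hypothesis. (A proof of it has
been announced \cite{Alp}, but we make no use of this.) As far as we
know, Theorem \ref{T3} has not been obtained before even under that
hypothesis.

The usual large sieve gains nothing from shortening the range for $q$,
because $Q^{1/2}$ of the fractions $1/q$ still lie within $Q^{-3/2}$ of
one another. However such clusters occur only near rationals with small
denominator. There we can approximate the relevant exponential sum, using
$L$-functions of smaller conductor, by a function which varies very
slowly. This leads to an asymptotic form of the large sieve, Lemma
\ref{asym}. The passage to a smaller conductor is an additive counterpart
of the complementary divisor in \cite{CIS}. The use of Dirichlet's
theorem to count Farey fractions goes back to Wolke \cite{Wol} and Baier
\cite{Bai}, and Harper and Soundararajan \cite{HS} have related variances
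in progressions to minor arc integrals. To reach fractional $k$ we use
the method of Radziwi\l\l\ and Soundararajan \cite{RS}, in the form given
by Heap, Radziwi\l\l\ and Soundararajan \cite{HRS}. The constant in
Theorem \ref{T3} will be read off from (\ref{CIS}).

\section{Mean-Values over Farey Fractions}

We may suppose that $\ep\le1/10$ and that $Q$ is large. We put
\[\eta=\ep/100,\quad\LL=\log Q,\quad\delta=Q^{-3/2-5\eta},\quad
R_0=Q^{1/2+6\eta},\quad R=Q^{1/2+99\eta}.\]
An interval $I=(Q_1,Q_1+\Delta]\subseteq(Q,2Q]$ will be called
\emph{short} if $\tfrac12Q^{1/2+\ep}\le\Delta\le Q^{1/2+\ep}$. The
intervals in the theorems are disjoint unions of short ones, so from now
on $I$ is short, and
\[\Omega:=\int_Iq\,dq\asymp\Delta Q.\]
A star on a sum restricts it to primitive characters or to reduced
residues, $\chi^*$ is the primitive character inducing $\chi$, and $\nu$
is an arbitrarily small positive constant.

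Let $W$ be a smooth function on $(0,\infty)$, which may depend on $Q$,
such that
\begin{equation}\label{W}
x^jW^{(j)}(x)\ll_{j,A}(1+xQ^{-\eta})^{-A}\qquad(j,A\ge0).
\end{equation}
Let $m(\ell)$ be coefficients supported on $1\le|\ell|\le Q^\eta$, with
$\sum|m(\ell)|\le Q^\eta$, and let $\theta$ be a fixed function on
$\mathbb Z$ of period $P$. The sum we shall study is
\[S_X(\alpha):=\sum_\ell m(\ell)\sum_{n\ge1}\theta(\ell n)
\frac{d_3(n)}{\sqrt n}W(n/X)e(\ell n\alpha).\]
It is important that we also average over the length $X$. Given
$N\in[1,Q^{3/2+\eta}]$ we therefore write
\[\|F\|^2:=\int_0^N|F_X|^2\frac{dX}{X}\]
for any quantity $F_X$ depending on $X$, and we set
\[\II:=1+\int_0^1\|S(\alpha)\|^2d\alpha.\]
Implied constants may depend on $\ep$, $\nu$, $\theta$ and the constants
in (\ref{W}), but all estimates are uniform in $I$, $N$ and the $m(\ell)$.

As in Gallagher's proof of the large sieve \cite{G1}, we will use the
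inequality
\begin{equation}\label{sob}
\left|\,\|F(\alpha)\|^2-\frac1{|\cA|}\int_{\cA}\|F\|^2\right|
\le2\int_{\cA}\|F\|\,\|F'\|,
\end{equation}
valid for $\alpha$ in an interval $\cA$. Since frequencies exceeding
$Q^{3/2+4\eta}$ make a negligible contribution to $S$, Parseval's
identity gives
\begin{equation}\label{der}
\delta\int_0^1\|S\|\,\|S'\|\ll Q^{-\eta}\II.
\end{equation}

We begin with the series $D(s,\alpha)=\sum d_3(n)e(n\alpha)n^{-s}$ for
rational $\alpha$. If $\chi$ is a character modulo $r$, with conductor
$r/w$, we claim that
\begin{equation}\label{Dchi}
\starsum_{b\bmod r}\overline{\chi}(b)D(s,b/r)=h(s,\chi)L(s,\chi^*)^3,
\end{equation}
where $h(s,\chi)$ is regular for $\Re(s)>0$ and
\begin{equation}\label{hb}
h(s,\chi)\ll r^{1/2}w^\nu\qquad(\Re(s)\ge\tfrac12).
\end{equation}
Indeed, the left side of (\ref{Dchi}) is
$\sum d_3(n)\tau(\overline\chi,n)n^{-s}$, with the usual Gauss sum. For
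$p^a\|r$ write $\chi=\chi_p\chi_p'$, with factors to the moduli $p^a$ and
$r/p^a$. Apart from a constant of modulus one our series is
\[L(s,\chi)^3\prod_{p^a\|r}\ \sum_{j\ge0}
d_3(p^j)\chi_p'(p^j)\tau(\overline{\chi_p},p^j)p^{-js}.\]
Suppose that $\chi_p$ has conductor $p^c$. If $c\ge1$ then
$\tau(\overline{\chi_p},p^j)$ vanishes unless $j=a-c$, when its modulus
is $p^{a-c/2}$. The local factor is then at most $d_3(p^{a-c})p^{a/2}$ in
modulus, for $\Re(s)\ge\frac12$. If $c=0$ we have a Ramanujan sum, which
vanishes for $j<a-1$ and has modulus at most $\min(p^j,p^a)$. The local
factor is then $O(d_3(p^a)p^{a/2})$. Replacing $L(s,\chi)$ by
$L(s,\chi^*)$ costs $O(1)$ for each $p\mid w$, and the claim follows.

Now let $\rho,T\ge1$. For a primitive character of conductor at most
$\rho$, and $|t|\le T$, the approximate functional equation
\cite[Theorem 5.3]{IK} yields
\[L(\tfrac12+it,\chi)\ll1+(\rho T)^\nu\int_{-\infty}^\infty
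\Bigl|\sum_{n\le(\rho T)^{1/2+\nu}}\chi(n)n^{-1/2-\nu-it-iv}\Bigr|
e^{-|v|}dv.\]
To the cube of this polynomial we apply the hybrid large sieve \cite{G2},
\[\sum_{r\le\rho}\ \starsum_{\chi\bmod r}\int_{-T}^T
\Bigl|\sum_{n\le Y}c_n\chi(n)n^{-it}\Bigr|^2dt\ll(\rho^2T+Y)\sum|c_n|^2.\]
After adjusting $\nu$, this bounds the sixth moment of
$L(\frac12+it,\chi)$ over the same family by
$O((\rho T)^\nu(\rho^2T+(\rho T)^{3/2}))$. On replacing $\rho$ by
$\rho/w$ and summing over $w$, we get the same bound for
$L(\frac12+it,\chi^*)$, with $\chi$ running over all characters. Hence
(\ref{Dchi}), (\ref{hb}) and orthogonality give the following.
\begin{lemma}\label{Dlem}
For $\rho,T\ge1$ we have
\[\sum_{r\le\rho}\ \starsum_{b\bmod r}\int_{-T}^T
|D(\tfrac12+it,b/r)|^2dt\ll(\rho T)^\nu
\left(\rho^2T+(\rho T)^{3/2}\right).\]
\end{lemma}

We next approximate $S_X$ near a reduced fraction $b/r$. By (\ref{Dchi})
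and (\ref{hb}), the only singularity of $D(s,\alpha)$ in
$\Re(s)\ge\frac12$ is at $s=1$, and the residue of $D(s,\alpha)x^{s-1}$
there is $F_\alpha(\log x)$, for a polynomial $F_\alpha$ of degree at
most $2$ with coefficients $O(1)$. Writing
$\theta(n)=\sum_{v\bmod P}\theta_ve(vn/P)$, we define
\[g_X(\beta):=\sum_{\ell,v}m(\ell)\theta_v\int_0^\infty
F_{\ell(b/r+v/P)}(\log x)W(x/X)e(\ell x\beta)\frac{dx}{\sqrt x}\]
and
\[E_X(\beta):=S_X(b/r+\beta)-g_X(\beta).\]
The dependence on $b/r$ is suppressed. We need the mean square of $E$
over $r\le\rho\le Q$ and $|\beta|\le B$.

Suppose first that $\theta=1$, and that the only coefficient is $m(1)=1$.
We insert a smooth partition of unity $\sum_YU(x/Y)=1$, where $Y$ runs
over powers of $2$ and $U$ is supported in $[\frac12,2]$. The values
$Y<1$ affect only $g$, and contribute $O(\LL^{1/2})$ to $\|E(\beta)\|$ in
total. Of the rest, those with $Y>XQ^{2\eta}$ are negligible. Thus we may
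suppose that $X\ge Q^{-2\eta}$ and $1\le Y\le Q^{3/2+3\eta}$. If we put
$V(x)=x^{-1}U(x/Y)W(x/X)$, then by Mellin inversion the corresponding
part of $E_X(\beta)$ is
\[\frac1{2\pi}\int_{-\infty}^\infty D(\tfrac12+it,b/r)
\int_0^\infty V(x)e(x\beta)x^{it}dx\,dt.\]
Integration by parts allows us to truncate at $|t|\le T:=Q^\nu(1+BY)$.
What remains is the Fourier transform of $V(x)H(x)$, where
\[H(x)=\frac1{2\pi}\int_{-T}^TD(\tfrac12+it,b/r)x^{it}dt.\]
We may bound this transform either pointwise, by Cauchy's inequality, or
in mean square, by Plancherel's theorem. The integral of its squared
modulus over $|\beta|\le B$ is therefore
\[\ll\min(B,Y^{-1})\int_0^\infty|H(x)|^2\frac{dx}x
\ll Q^\nu\frac BT\int_{-T}^T|D(\tfrac12+it,b/r)|^2dt.\]
By Lemma \ref{Dlem} the sum over $b/r$ is
$O(Q^{O(\nu)}B(\rho^2+\rho^{3/2}(BY)^{1/2}))$. Differentiating with
respect to $\beta$ merely replaces $V(x)$ by $2\pi ixV(x)$.

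In general we apply this to each pair $\ell,v$, with $\ell\beta$ in place
of $\beta$, noting that $|\ell|Y\le\delta^{-1}$. The fraction
$\ell(b/r+v/P)$ has denominator at most $P\rho$, and any given value
modulo $1$ arises from at most $|\ell|\le Q^\eta$ fractions $b/r$. The
sum over $\ell$ costs a further factor $Q^{2\eta}$. We have thus proved
our second lemma.
\begin{lemma}\label{Elem}
For $1\le\rho\le Q$ and $0<B\le1$ we have
\[\sum_{r\le\rho}\ \starsum_{b\bmod r}\int_{-B}^B
\left(\|E\|^2+\delta^2\|E'\|^2\right)d\beta
\ll Q^{4\eta}B\left(\rho^2+\rho^{3/2}(B/\delta)^{1/2}\right).\]
\end{lemma}

The \emph{major arcs} will be the intervals $|\alpha-b/r|\le(rR)^{-1}$
with $r\le R_0$. They remain disjoint modulo $1$ when their lengths are
multiplied by $Q^\eta$. Applying Lemma \ref{Elem} to each range
$\rho/2<r\le\rho$, with $B=2Q^\eta/(\rho R)$, we find that
\begin{equation}\label{E1}
\sum_{r\le R_0}\ \starsum_{b\bmod r}\int_{|\beta|\le Q^\eta/(rR)}
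\|E\|^2d\beta\ll\LL Q^{5\eta}R_0/R\ll Q^{-\eta}.
\end{equation}
Hence the numbers
\[\Phi=\Phi(b/r):=\int_{|\beta|\le Q^\eta/(rR)}\|g(\beta)\|^2d\beta\]
satisfy
\begin{equation}\label{Phi}
\sum_{r\le R_0}\ \starsum_{b\bmod r}\Phi(b/r)\ll\II.
\end{equation}

It will not be necessary to evaluate $g$. We need only show that
\[G(\beta):=|\beta|\,\|g(\beta)\|^2\]
varies slowly. Fix the sign of $\beta=\pm e^u$ and substitute $x=ye^{-u}$
in the definition of $g$. This shows that
$e^{u/2}g_X(\beta)=\gamma(u,Xe^u)$, where $\gamma(u,\xi)$ is a polynomial
in $u$ of degree at most $2$, for each $\xi$. Thus
\[G(\pm e^u)=\int_0^{Ne^u}|\gamma(u,\xi)|^2\frac{d\xi}\xi.\]
Since all norms on the space of quadratic polynomials are equivalent, we
have
\[|\gamma(u,\xi)|^2+\LL^2|\partial_u\gamma(u,\xi)|^2
\ll\LL^{-1}\int_u^{u+\eta\LL}|\gamma(u',\xi)|^2du'.\]
We integrate this against $d\xi/\xi$ for $\xi\le Ne^u$, and on the right
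we extend the range to $\xi\le Ne^{u'}$. When $e^u\le(rR)^{-1}$ the right
side becomes $O(\Phi/\LL)$. It follows that $G\ll\Phi/\LL$. It also
follows that
\[\frac d{du}G(\pm e^u)\ge-C\Phi/\LL^2\]
for a constant $C$, because the term arising from the upper limit of
integration is non-negative. These two facts together control the
variation of $G$.
\begin{lemma}\label{Glem}
For $r\le R_0$, both the maximum and the total variation of $G$ on
$Q^{-2}\le\pm\beta\le(rR)^{-1}$ are $O(\Phi/\LL)$.
\end{lemma}

We are now in a position to sum over fractions $a/q$. Let $\cQ$ be either
the set of multiples of $d$ in $I$, where $d$ is $1$ or a prime up to
$\LL^2$, or else the set of primes in $I$. We put $\varrho=1/d$ in the
first case and $\varrho=1/\LL$ in the second. Suppose that $b/r$ is
reduced, with $r\le R$. Then an interval of length $Y\gg rQ^\eta$
contains
\begin{equation}\label{row}
O(\omega(j)Y/r)
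\end{equation}
elements $q\in\cQ$ with $bq\equiv-j\pmod r$. Here, in the first case, we
take $\omega(j)=1/d$ if $(d,r)=1$, and otherwise we let $\omega(j)$ be
the indicator function of $d\mid j$. In the second case the
Brun--Titchmarsh theorem allows us to take $\omega(j)=r/(\phi(r)\LL)$ for
$(j,r)=1$, and $\omega(j)=0$ otherwise. In every case
\begin{equation}\label{om}
\sum_{j\in\mathcal J}\omega(j)\ll\varrho|\mathcal J|
\quad\mbox{and}\quad
\sum_{1\le|j|\le Q}\frac{\omega(j)}{|j|}\ll\varrho\LL,
\end{equation}
for any interval $\mathcal J$ of length at least $Q^\eta$.

The fractions $a/q$ lying in an interval $\cA$, with $q\in I$, correspond
to primitive integer points in the convex region
\[\cR=\{(a,q)\in\mathbb R^2:\ q\in I,\ a/q\in\cA\},\]
whose area is $|\cR|=\Omega|\cA|$. Given $b/r$ we put $j=ar-bq$, and we
complete $j$ to a unimodular system of integer coordinates $(j',j)$. Let
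$J$ be the length of the range of $j$ on $\cR$. By convexity, for each
value of $j$ the variable $j'$ lies in an interval of length at most
$2|\cR|/J$. Thus $q$ lies in an interval of length at most $2r|\cR|/J$.

Each gap between major arcs has length at least $\frac12R_0^{-2}$, and so
can be divided into intervals $\cA$ with $\delta\le|\cA|\le2\delta$. We
apply Dirichlet's theorem to the midpoint $\alpha$ of such an interval,
obtaining $|r\alpha-b|\le R^{-1}$ with $r\le R$. Necessarily $r>R_0$. We
then have $rQ\delta\le J\ll RQ\delta+\Delta/R$ and
$|\cR|\asymp Q^{95\eta}$, whence
\begin{equation}\label{fat}
J\ge Q^\eta\quad\mbox{and}\quad|\cR|/J\gg Q^\eta.
\end{equation}
By (\ref{row}) and (\ref{om}) there are $O(\varrho\Omega\delta)$
fractions in $\cA$ with $q\in\cQ$. In view of (\ref{sob}) and
(\ref{der}), the sum of $\|S(a/q)\|^2$ over all such fractions off the
major arcs is $O(\varrho\Omega\II)$.

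On a major arc we have $a/q=b/r+\beta$, where $\beta=j/(rq)$ and
$1\le|j|\le Q$. According to Lemma \ref{Glem},
\begin{equation}\label{gpt}
\|g(\beta)\|^2\ll\frac{rQ\Phi}{|j|\LL}.
\end{equation}
By (\ref{row}) each $j$ occurs $O(\omega(j)\Delta/r)$ times. Hence
(\ref{om}) and (\ref{Phi}) show that the total contribution from $g$ is
also $O(\varrho\Omega\II)$.

To handle $E$ we take $\rho/2<r\le\rho$ and $B=2^i\delta\ll(\rho R)^{-1}$.
We divide the range $B/2<|\beta|\le B$, or the range $|\beta|\le\delta$
if $i=0$, into intervals of length $\delta$. On one of these $j=rq\beta$
takes $O(1+rQ\delta+r\Delta B)=O(Q^\eta)$ values. For each value, $q$ is
confined to one class modulo $r$ and to an interval of length
$O(Q\delta/B)$. Since $Q\delta/(\rho B)\gg Q\delta R\ge1$, our interval
contains $O(Q^{1+\eta}\delta/(\rho B))$ fractions. By (\ref{sob}) and
Lemma \ref{Elem}, the contribution for the pair $\rho,B$ is
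\[\ll Q^{1+5\eta}\left(\rho+(\rho B/\delta)^{1/2}\right)
\ll Q^{3/2+11\eta}.\]
There are $O(\LL^2)$ pairs, so that
\begin{equation}\label{E2}
\sum\|E(a/q-b/r)\|^2\ll Q^{-\eta}\Omega,
\end{equation}
the sum being over all fractions on the major arcs with $q\in I$. We may
summarize these estimates as follows.
\begin{lemma}\label{upper}
We have
\[\sum_{q\in\cQ}\ \starsum_{a\bmod q}\|S(a/q)\|^2\ll\varrho\,\Omega\II.\]
\end{lemma}

When $q$ runs over the whole of $I$ the argument can be made to give an
asymptotic formula. We take $0<a<q$, treating the arc about $0$ as two
halves, at $0/1$ and $1/1$. Fix a modulus $P_0$ and a residue class
$\mathcal C$ of pairs $(a,q)$ modulo $P_0$, with $(a,q,P_0)=1$. Put
\[c_0=P_0^{-2}\prod_{p\nmid P_0}(1-p^{-2}).\]
Suppose that $|j|\le Q$ on $\cR$, and that both $J$ and $|\cR|/J$ exceed
a fixed positive power of $Q$. We claim that the number of primitive
points of $\mathcal C$ in $\cR$ is then
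\begin{equation}\label{count}
(c_0+o(1))|\cR|.
\end{equation}
We work with the coordinates $(j',j)$. The length of the $j$-th row is a
concave function of $j$, so that any class to a fixed modulus $n$ has
$|\cR|/n^2+O(J+|\cR|/J)$ points in $\cR$. This allows us to sift out
common prime factors $p\le y$, for any fixed $y\ge P_0$. The number of
points having a common prime factor $p>y$ is
\[\ll\frac{|\cR|}J+\sum_{j\not=0}\ \twosum{p\mid j}{p>y}
\left(\frac{|\cR|}{Jp}+1\right)
\ll\frac{|\cR|}y+\frac{|\cR|\LL}J+J\LL,\]
as one sees by taking $p\le J$ and $p>J$ separately. Since $y$ is
arbitrary, (\ref{count}) follows.

By (\ref{fat}) this applies to each interval $\cA$ in the gaps between
the major arcs. Thus (\ref{sob}) and (\ref{der}) show that the sum of
$\|S(a/q)\|^2$ over the gaps is $c_0\Omega$ times the integral of
$\|S\|^2$ over the gaps, with error $o(\Omega\II)$.

On the major arcs we compare our sum with $c_0\Omega$ times the integral
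over $(rQ)^{-1}\le|\beta|\le(rR)^{-1}$. By (\ref{E1}), (\ref{E2}), Lemma
\ref{upper} and Cauchy's inequality, we may replace $S$ by $g$ in both,
at a cost $o(\Omega\II)$. Fix $\kappa\in(0,\eta)$. By (\ref{gpt}) and
Lemma \ref{Glem}, the range $|\beta|\le Q^{\kappa-1}/r$ contributes
$O(\kappa\Omega\Phi)$ to each. We divide the rest of the arc into
$O(\LL/\kappa)$ intervals $\cA$, on each of which $\log|\beta|$ changes
by an amount between $\kappa$ and $2\kappa$. If $b/r+\beta_0\in\cA$ then
\[J\asymp\kappa rQ|\beta_0|\ge\kappa Q^\kappa\quad\mbox{and}\quad
|\cR|/J\asymp\Delta/r\ge Q^\eta,\]
so that (\ref{count}) is available. Moreover, if $v_{\cA}$ is the
variation of $G$ on this interval, we have
\[\|g(\beta)\|^2=|\beta_0|^{-1}
\left\{G(\beta_0)+O(\kappa\Phi/\LL+v_{\cA})\right\}\]
there. For large $Q$ the two quantities being compared therefore differ
by $O(\kappa\Omega(\kappa\Phi/\LL+v_{\cA}))$ on $\cA$. By Lemma
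\ref{Glem} this adds up to $O(\kappa\Omega\Phi)$ for the arc, and by
(\ref{Phi}) to $O(\kappa\Omega\II)$ in all. The implied constants do not
depend on $\kappa$, which may be taken as small as we please. This
establishes the main result of the section.
\begin{lemma}\label{asym}
Let $\mathfrak n$ be the set of $\alpha\in[0,1]$ for which
$|r\alpha-b|\ge Q^{-1}$ for all reduced fractions $b/r$ with $r\le R_0$.
Then
\[\sum_{q\in I}\ \starsum_{\substack{0<a<q\\(a,q)\in\mathcal C}}
\|S(a/q)\|^2=c_0\Omega\int_{\mathfrak n}\|S(\alpha)\|^2d\alpha
+o(\Omega\II),\]
uniformly for short intervals $I\subseteq(Q,2Q]$.
\end{lemma}
The integral here does not depend on $I$, and this is all we shall need
to know about its value.

\section{Proof of the Theorems}

Write
\[A_X(\chi):=\sum_{n\ge1}\frac{d_3(n)\chi(n)}{\sqrt n}W(n/X),\qquad
M(\chi):=\sum_\ell m(\ell)\chi(\ell).\]
When $\theta=1$ the usual argument with Gauss sums gives
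\begin{equation}\label{gauss}
\frac q{\phi(q)}\starsum_{\chi\bmod q}\|A(\chi)\|^2|M(\chi)|^2
\le\starsum_{a\bmod q}\|S(a/q)\|^2.
\end{equation}
We will specify $W$ through its Mellin transform $\widetilde W(u)$, for
$\Re(u)>0$.

For Theorems \ref{T1} and \ref{T2} we take $N=Q^{3/2+\eta}$ and use only
positive $\ell$. We treat the characters with $\chi(-1)=(-1)^{\mathfrak a}$
separately for $\mathfrak a=0$ and $1$. Fix a smooth, real, even function
$\psi$, supported in $[-\eta,\eta]$ and with integral $1$, and set
\[\widetilde W(u)=\frac{\pi^{-3u/2}}u\,
\frac{\Gamma(\frac14+\frac{\mathfrak a+u}2)^3}
{\Gamma(\frac14+\frac{\mathfrak a}2)^3}
\int_{-\eta}^\eta\psi(v)Q^{vu}dv.\]
Then $W$ is an average of dilates of a fixed weight by the factors $Q^v$,
so that (\ref{W}) holds. The functional equation shows that
\[L(\tfrac12,\chi)^3=A_X(\chi)+\epsilon_\chi^3\overline{A_{q^3/X}(\chi)}\]
for primitive $\chi$ and every $X>0$, where $|\epsilon_\chi|=1$.
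Averaging over $Q^{-\eta/2}\le Xq^{-3/2}\le Q^{\eta/2}$ we deduce that
$|L(\frac12,\chi)|^6\ll\LL^{-1}\|A(\chi)\|^2$.

To estimate $\II$, let $f$ be a random completely multiplicative
function, the $f(p)$ being independent and uniform on the unit circle.
Then $\II=1+\E\|A(f)M(f)\|^2$. We put
\[u=\frac{1+i\tau}{\LL},\qquad Z=\prod_p(1-f(p)p^{-1/2-u})^{-1},\]
noting that the product for $Z^3$ converges in mean square. On this line
we have $A_X(f)=(2\pi i)^{-1}\int Z^3\widetilde W(u)X^udu$, with
$\widetilde W(u)\ll\LL(2+|\tau|)^{-100}$. Moreover
$\int_0^NX^{2/\LL}dX/X\ll\LL$. Thus Cauchy's inequality, (\ref{gauss})
and Lemma \ref{upper} produce
\begin{equation}\label{six}
\sum_{q\in\cQ}\ \starsum_{\chi\bmod q}|L(\tfrac12,\chi)|^6|M(\chi)|^2
\ll\varrho\Omega\left(\frac1{\LL}+\int_{-\infty}^\infty
\frac{\E|Z^3M(f)|^2}{(2+|\tau|)^{100}}d\tau\right).
\end{equation}
By orthogonality we also have
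\begin{equation}\label{zero}
\sum_{q\in\cQ}\ \starsum_{\chi\bmod q}|M(\chi)|^2
\ll\varrho\Omega\,\E|M(f)|^2.
\end{equation}

We now choose the polynomials $M$, following \cite{RS} and \cite{HRS}.
Let $K_1=\log\LL$ and $K_{j+1}=\log K_j$, and let $j_0$ be the last index
for which $K_j\ge C_0$, where $C_0$ is a large constant. Put $T_0=1$ and
$T_j=Q^{1/K_j^2}$ for $1\le j\le j_0$. The sum of $1/p$ over
$T_{j-1}<p\le T_j$ is then at most $2K_j$. With an absolute constant
$C_1>0$, to be fixed in (\ref{C1}), we set $n_j=\lceil(C_1+1)K_j\rceil$
and
\[\cP_j=\sum_{T_{j-1}<p\le T_j}\frac{\chi(p)}{\sqrt p},\qquad
\cN_j(a)=\sum_{n=0}^{20n_j}\frac{(a\cP_j)^n}{n!}\qquad(-3\le a\le3).\]
Comparison with the exponential series shows that
\begin{equation}\label{tay}
|\cN_j(a)-e^{a\cP_j}|\le e^{9|\cP_j|-20n_j}\quad\mbox{and}\quad
|\cP_j/n_j|^{n_j}\le e^{9|\cP_j|-n_j}.
\end{equation}
For $0\le v\le j_0$ we define
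\[M_{v,a}(\chi):=(\cP_{v+1}/n_{v+1})^{n_{v+1}}\prod_{j\le v}\cN_j(a),\]
the first factor being omitted when $v=j_0$. The length of this
polynomial and the sum of the moduli of its coefficients are both at most
$\prod_je^3T_j^{20n_j}=Q^{O(1/C_0)}$. We choose $C_0$ so that this is at
most $Q^\eta$.

Given $\chi$, let $v\le j_0$ be maximal such that $|\cP_j|\le n_j$ for
all $j\le v$, and put $y=|\exp(\cP_1+\ldots+\cP_v)|$. Then (\ref{tay})
implies that $|M_{v,a}(\chi)|\gg y^a$. Since
$x^{2k}\le x^6y^{2k-6}+y^{2k}$ for $x\ge0$ and $0\le k\le3$, it follows
that
\begin{equation}\label{interp}
|L(\tfrac12,\chi)|^{2k}\ll\sum_{v=0}^{j_0}\left(
|L(\tfrac12,\chi)|^6|M_{v,k-3}(\chi)|^2+|M_{v,k}(\chi)|^2\right).
\end{equation}

We must therefore estimate $\E|Z^cM_{v,k-c}(f)|^2$ for $c=0$ and $c=3$.
From here on $\cP_j$ and $\cN_j$ are formed with $f$ in place of $\chi$,
and $Z_j$ is the part of $Z$ with $T_{j-1}<p\le T_j$. For complex $a$
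with $|a|\le13$, expansion in powers of $f(p)$ gives
\begin{equation}\label{local}
1\le\E\left|\frac{e^{af(p)/\sqrt p}}{(1-f(p)p^{-1/2-u})^c}\right|^2
=1+\frac{|cp^{-u}+a|^2}p+O(p^{-2}).
\end{equation}
Since $e^{18|\cP_j|}\le\sum_{\xi^4=1}|e^{13\xi\cP_j}|^2$, there is an
absolute constant $C_1$ for which
\begin{equation}\label{C1}
\E\left(|Z_j|^{2c}e^{18|\cP_j|}\right)\le e^{2C_1K_j}.
\end{equation}
It now follows from (\ref{tay}) and Minkowski's inequality that
\[\E|Z_j^c\cN_j(a)|^2\le(1+e^{-K_j})^2\,\E|Z_j^ce^{a\cP_j}|^2,\qquad
\E|Z_j^c(\cP_j/n_j)^{n_j}|^2\le e^{-2K_j}.\]
By (\ref{local}) with $a=0$, the part of $Z^c$ with $p>T_j$ has mean
square $O(K_j^{18})$. When $a=k-c$ we have
\[|cp^{-u}+a|^2\le k^2+36\min(2,|u|\log p),\]
so that the product of (\ref{local}) over $p\le Q$ is
$O(\LL^{k^2}(2+|\tau|)^{72})$. The different ranges of primes are
independent, and $K_{j_0}<e^{C_0}$. Hence
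\begin{align*}
\sum_{v=0}^{j_0}\E|Z^cM_{v,k-c}(f)|^2
&\ll\LL^{k^2}(2+|\tau|)^{72}
\Bigl(K_{j_0}^{18}+\sum_{j\le j_0}K_j^{18}e^{-2K_j}\Bigr)\\
&\ll\LL^{k^2}(2+|\tau|)^{72}.
\end{align*}
Since $j_0\le\LL$, we may combine this with (\ref{six}), (\ref{zero}) and
(\ref{interp}) to obtain
\begin{equation}\label{prim}
\sum_{q\in\cQ}\ \starsum_{\chi\bmod q}|L(\tfrac12,\chi)|^{2k}
\ll\varrho\,\Omega\LL^{k^2}.
\end{equation}

Theorem \ref{T2} is the case in which $\cQ$ consists of primes. For
Theorem \ref{T1} we must add the imprimitive characters. If $\chi$ has
conductor $q/w$ then
$|L(\frac12,\chi)|^{2k}\ll w^{1/4}|L(\frac12,\chi^*)|^{2k}$. For given
$w$ the conductors lie in $(Q_1/w,(Q_1+\Delta)/w]$, and this is contained
in an interval which is short with respect to $Q_1/w$. By (\ref{prim}),
or trivially if $Q_1/w$ is bounded, these characters contribute
\[\ll w^{1/4}(Q/w)^{3/2+\ep}\LL^{k^2}\ll w^{-5/4}\Omega\LL^{k^2}.\]
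Theorem \ref{T1} follows on summing over $w$.

For Theorem \ref{T3} we take $N=(2Q)^{3/2}$ and
\[\widetilde W(u)=\pi^{-3u/2}\Gamma(\tfrac14+\tfrac u2)^3,\]
the only non-zero coefficients being $m(1)=m(-1)=\frac12$. For any fixed
$\theta$ we have
\begin{equation}\label{par}
\int_0^1|S_X(\alpha)|^2d\alpha\ll\sum_n\frac{d_3(n)^2}nW(n/X)^2
\ll\min(X,\LL^8)\qquad(X\le N),
\end{equation}
so that $\II\ll\LL^9$. Let $S^0$ be the sum with $\theta=1$, and put
\[\widehat S_X(\chi):=\starsum_{a\bmod q}\overline\chi(a)S^0_X(a/q).\]
This vanishes if $\chi$ is odd. If $\chi$ is even and non-principal then
(\ref{Dchi}) shows that
\[\widehat S_X(\chi)=\frac1{2\pi}\int_{-\infty}^\infty
h(\tfrac12+it,\chi)L(\tfrac12+it,\chi^*)^3\widetilde W(it)X^{it}dt.\]
By Plancherel's theorem and (\ref{hb}), the characters of a given
conductor $q/w>1$ therefore satisfy
\begin{equation}\label{imp}
\sum_\chi\|\widehat S(\chi)\|^2\ll qw^{2\nu}\cM(q/w).
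\end{equation}
When $\chi$ is primitive $h$ is the Gauss sum $\tau(\overline\chi)$, and
the functional equation shows that $|\widehat S_X(\chi)|$ is invariant
under $X\mapsto q^3/X$. In this case Plancherel's theorem gives
\begin{equation}\label{Mid}
\cM(q)=\frac{4\pi}q\starsum_{\chi\bmod q}\int_0^{q^{3/2}}
|\widehat S_X(\chi)|^2\frac{dX}X.
\end{equation}
In particular, if $d$ is $1$ or a prime up to $\LL^2$, then Lemma
\ref{upper} yields
\begin{equation}\label{Mup}
\sum_{q\in I,\ d\mid q}\frac q{\phi(q)}\cM(q)\ll d^{-1}\Omega\LL^9.
\end{equation}

In order to use Lemma \ref{asym} we impose primitivity at small primes
only. Fix $z\ge2$, let $P=\prod_{p\le z}p$, and define
\[\cM_z(q):=\frac{4\pi}{\phi(q)}\prod_{p\mid(q,P)}\left(1-\frac1p\right)
\sum_\chi\|\widehat S(\chi)\|^2,\]
where $\chi$ runs over characters modulo $q$ whose conductor $q/w$ has
$(w,P)=1$. For $d\mid(q,P)$, let $\Pi_d$ be the operator which averages a
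function of the reduced residue $a$ over those residues $a+vq/d$, with
$v\bmod d$, which are coprime to $d$. This is the orthogonal projection
on to the span of the characters with $d\mid w$. Hence
\[\cM_z(q)=4\pi\prod_{p\mid(q,P)}\left(1-\frac1p\right)
\starsum_{a\bmod q}\Bigl\|\sum_{d\mid(q,P)}\mu(d)\Pi_dS^0(a/q)\Bigr\|^2.\]
The inner sum is a linear combination of the values $S^0(a/q+v/P)$, with
coefficients depending only on the class of $(a,q)$ modulo $P^2$. For
each class it is therefore of the form $S(a/q)$, with a fixed $\theta$ of
period $P$. We apply Lemma \ref{asym} to each class, and find that
\begin{equation}\label{Mz}
\sum_{q\in I}\cM_z(q)=C(z,Q)\Omega+o(\Omega\LL^9),
\end{equation}
for some quantity $C(z,Q)$ which is independent of $I$.

By (\ref{Mid}), the difference $\cM_z(q)-\cM(q)$ is the sum of four
non-negative parts. We estimate these with constants independent of $z$.
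The first comes from primitive characters with $X\le q^{3/2}$, and is
\[\Bigl(\prod_{p\mid q,\ p>z}(1-p^{-1})^{-1}-1\Bigr)\cM(q)
\le\frac q{\phi(q)}\cM(q)\sum_{p\mid q,\ p>z}\frac1p.\]
The primes $p>\LL^2$ contribute $O(\LL^{-1})$ to the last sum. Thus
(\ref{Mup}) shows that the total for $q\in I$ is
$O((z^{-1}+\LL^{-1})\Omega\LL^9)$.

The second part comes from primitive characters with $X>q^{3/2}$, and is
at most
\[4\pi\starsum_{a\bmod q}\int_{Q^{3/2}}^{(2Q)^{3/2}}
|S_X^0(a/q)|^2\frac{dX}X.\]
We apply Lemma \ref{asym} with $P_0=1$, for $N=(2Q)^{3/2}$ and for
$N=Q^{3/2}$, and subtract. By (\ref{par}) the total is $o(\Omega\LL^9)$.

The third part comes from non-principal characters with $w>1$, for which
necessarily $w>z$. By (\ref{imp}) it is
\[\ll\twosum{q=wq_1}{w>z,\ q_1>1}w^{1/4}\frac{q_1}{\phi(q_1)}\cM(q_1).\]
We sum over $q_1$ using (\ref{Mup}), just as in the proof of Theorem
\ref{T1}, and obtain a total $O(z^{-1/4}\Omega\LL^9)$.

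Lastly, for the principal character we have
\[|\widehat S_X(\chi_0)|\le\sum_n\frac{d_3(n)(n,q)}{\sqrt n}|W(n/X)|
\ll X^{1/2}Q^\eta,\]
which leads to a total $O(\Delta Q^{1/2+3\eta})$.

We now see from (\ref{Mz}) that, for each fixed $z$,
\[\sum_{q\in I}\cM(q)=\left\{C(z,Q)+O(z^{-1/4}\LL^9)+o(\LL^9)\right\}
\int_Iq\,dq.\]
The same formula holds for $(Q,2Q]$, since this is a disjoint union of
short intervals. We may thus eliminate $C(z,Q)$ and then let $z$ tend to
infinity, with the following result.
\begin{lemma}\label{same}
Uniformly for short intervals $I\subseteq(Q,2Q]$ we have
\[\frac1\Omega\sum_{q\in I}\cM(q)
=\frac2{3Q^2}\sum_{Q<q\le2Q}\cM(q)+o(\LL^9).\]
\end{lemma}

It remains to check that $\cM_0$ behaves in the same way. If $\phi^*(q)$
is the number of primitive characters then
$\phi^\flat(q)=\frac12\phi^*(q)+O(1)$. The function
\[\lambda(q):=\frac{\phi^*(q)}q\prod_{p\mid q}
\frac{(1-1/p)^5}{1+4/p+1/p^2}\]
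is multiplicative, and $(\lambda*\mu)(p^a)$ is $O(1/p)$ for $a=1,2$ and
vanishes for $a\ge3$. Hence $\sum_{q\le x}\lambda(q)=c_1x+O(x^{1/4})$,
with $c_1>0$. Partial summation then gives
\[\sum_{q\in I}\cM_0(q)\sim c_2\LL^9\int_Iq\,dq\]
with a constant $c_2>0$, both for short intervals and for $I=(Q,2Q]$. By
(\ref{CIS}), the right side in Lemma \ref{same} is therefore
$(c_2+o(1))\LL^9$. It follows that
\[\sum_{q\in I}\cM(q)\sim\sum_{q\in I}\cM_0(q)\]
uniformly for short intervals, and this proves Theorem \ref{T3}.

\end{document}
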